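\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip\noindent}

\title{\bf Random Matrices on Pairs of Sets:\\ Chevet's Inequality for Every Distribution and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The norm of a random matrix between two normed spaces is a supremum over a pair of sets, and many guarantees in dimension reduction and signal recovery depend on estimating it. For Gaussian matrices, Chevet's inequality shows that the two sets can be handled one at a time. The known extensions concern special distributions or special sets, or they lose a factor such as the sub-Gaussian norm, which is large for sparse matrices.

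We prove a two-sided Chevet inequality for every matrix with i.i.d.\ mean zero entries of finite variance and every pair of bounded sets. The constants are absolute. The only error is additive: it is the size of the largest entry times the square root of the logarithm of the dimension, and this order is optimal. We deduce a matrix deviation inequality for products $BA$ in which no sub-Gaussian norm and no logarithm multiplies the complexity of the set. The proof rests on two information-theoretic tools. We give applications to operator norms, edge discrepancy in random graphs, singular values of products and low-rank recovery.
\end{abstract}

\section{Introduction}
Let $A\in\R^{m\times n}$ be a random matrix, and let $S\subset\R^m$ and $T\subset\R^n$ be non-empty bounded sets. This paper is about
$$\|A\|_{S,T}:=\sup_{y\in S,\,x\in T}|\inp{y}{Ax}|.$$
Every operator norm has this form. After decoupling, the same quantity also controls how far $A$ is from an isometry on a set, which is the basic question in sketching and compressed sensing.

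Write $\rad(T):=\sup_{x\in T}\|x\|_2$, and let $w(T):=\E\sup_{x\in T}\inp gx$ be the Gaussian width, where $g$ is a standard Gaussian vector. For a standard Gaussian matrix, Chevet's inequality \cite{chevet} states that
\begin{equation}\label{eq:chevet}
\E\sup_{y\in S,\,x\in T}\inp y{Ax}\le \rad(S)\,w(T)+\rad(T)\,w(S).
\end{equation}
Each term on the right is obtained by fixing one of the two vectors before the matrix is drawn. This interpretation makes sense for any distribution, and it leads us to define
$$W_A(S,T):=\sup_{y\in S}\E\sup_{x\in T}|\inp y{Ax}|+\sup_{x\in T}\E\sup_{y\in S}|\inp y{Ax}|.$$
When $A$ has i.i.d.\ entries, this involves only norms of the random \emph{vectors} $A^Ty$ and $Ax$, whose coordinates are i.i.d. Clearly $W_A(S,T)\le 2\,\E\|A\|_{S,T}$. We ask whether the inequality can be reversed.

For arbitrary sets, Chevet type inequalities were proved for exponential entries by Adamczak et al.\ \cite{allpt} and for Weibull entries with shape parameter in $[1,2]$ by Lata{\l}a and Strzelecka \cite{ls1}. Those proofs use a chaining description of the two terms of $W_A(S,T)$, which fails for sparse entries. For entries with sub-Gaussian norm $K$, inequality \eqref{eq:chevet} holds with an extra factor $CK$ \cite[Section 8.7]{vershynin}, but it is then far from two-sided when $K$ is large. More is known for special sets. Seginer \cite{seginer} treated two Euclidean balls and all distributions. Lata{\l}a and Strzelecka \cite{ls2} treated $\ell_p$ balls, with constants that depend on the growth of the moments of the entries.

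The theory of near isometries on sets, which goes back to Gordon \cite{gordon}, has a similar gap. Improving on Liaw et al.\ \cite{liaw}, Jeong, Li, Plan and Y{\i}lmaz \cite{jlpy} showed that if $A$ has independent, mean zero, isotropic rows with sub-Gaussian norm at most $K$, then for every fixed matrix $B$,
\begin{equation}\label{eq:jlpy}
\E\sup_{x\in T}\big|\|BAx\|_2-\|B\|_F\|x\|_2\big|\le CK\sqrt{\log K}\,\|B\|\,[w(T)+\rad(T)].
\end{equation}
They also showed that the dependence on $K$ in the corresponding tail bound is optimal in the worst case. For a given set, however, the loss can be severe. A sparse sign matrix of density $p$ has $K^2\log K\asymp 1/p$, so \eqref{eq:jlpy} asks for $pm\gtrsim w^2(T)$ non-zero entries per column. A dense Gaussian embedding needs no more than that. Bourgain, Dirksen and Nelson \cite{bdn} obtained bounds for sparse sign matrices that adapt to $T$, at the cost of several logarithmic factors. For subspaces, Tikhomirov \cite{tikhomirov} reduced the loss in the upper estimate to iterated logarithms, and Heidary \cite{heidary} recently attained the parameters conjectured by Nelson and Nguyen. Both arguments use the linear structure of the set. See also \cite{pv} for matrices with independent columns.

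We show that Chevet's principle holds for every distribution and every pair of sets. Throughout,
$$M:=\Big(\E\max_{i,j}A_{ij}^2\Big)^{1/2},\qquad L:=\log(emn).$$

\begin{theorem}\label{thm:main}
Let $A\in\R^{m\times n}$ have i.i.d.\ mean zero entries with finite variance, and let $S\subset\R^m$ and $T\subset\R^n$ be bounded. Then
$$\tfrac12W_A(S,T)\le\E\|A\|_{S,T}\le C\Big[W_A(S,T)+M\sqrt L\,\rad(S)\rad(T)\Big],$$
where $C$ is an absolute constant.
\end{theorem}

The theorem determines $\E\|A\|_{S,T}$ up to an absolute constant as soon as it exceeds a fixed multiple of $M\sqrt L\,\rad(S)\rad(T)$. This additive term has the same form as in the bound of Bandeira and van Handel \cite{bvh} for the spectral norm. Proposition \ref{prop:lower} shows that $\sqrt L$ cannot be replaced by $o(\sqrt L)$, whatever the value of $C$.

Since $S$ is arbitrary, it may be the image of $T$ under an independent copy of $A$. This gives a distribution-free counterpart of \eqref{eq:jlpy}. Define the \emph{width of $T$ with respect to $A$} by
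$$w_A(T):=\sup_{\|y\|_2=1}\E\sup_{x\in T}|\inp{y}{Ax}|.$$

\begin{theorem}\label{thm:dev}
Let $A\in\R^{m\times n}$ have i.i.d.\ entries with mean zero and variance one, let $B\in\R^{l\times m}$ be fixed, and let $T\subset\R^n$ be bounded. Then
$$\E\sup_{x\in T}\big|\|BAx\|_2-\|B\|_F\|x\|_2\big|\le C\|B\|\big[w_A(T)+M\sqrt L\,\rad(T)\big].$$
If $|A_{ij}|\le M_\infty$ almost surely and $u\ge0$, then with probability at least $1-e^{-u^2}$ the supremum is at most $C\|B\|\big[w_A(T)+M_\infty(\sqrt L+u)\rad(T)\big]$.
\end{theorem}

The width $w_A(T)$ is the right measure of complexity. Let $B=I_m$ and let $T$ lie in the unit sphere. By Theorem \ref{thm:dev}, the expected distortion of $A/\sqrt m$ on $T$ is at most $\varepsilon$ once $m\ge C\varepsilon^{-2}(w_A^2(T)+M^2L)$. Conversely, if the expected distortion is at most $1$, then $w_A(T)\le\E\sup_{x\in T}\|Ax\|_2\le2\sqrt m$.

For sub-Gaussian entries we have $w_A(T)\lesssim K[w(T)+\rad(T)]$ and $M\lesssim K\sqrt L$, so the factor $\sqrt{\log K}$ in \eqref{eq:jlpy} disappears when $w(T)\ge L\rad(T)$. For the sets in Sections \ref{sec:products} and \ref{sec:lowrank}, the factor $K$ disappears from the main term too. On the other hand, \eqref{eq:jlpy} allows dependence within a row and contains no logarithm of the dimension, so Theorem \ref{thm:dev} does not imply it.

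To prove Theorem \ref{thm:main}, we study the pair $(x,y)$ that attains the supremum. We disclose the large coordinates of $y$ to an observer, a few at a time, and ask how much this changes the law of the corresponding rows of $A$. Two tools are needed.

The first describes the effect of a change of law on a sum of independent variables. For a bounded random variable $Z$, let $\Lambda_Z(\lambda):=\log\E e^{\lambda Z}$, and let $\Lambda_Z^*$ be its Legendre transform. We write $U\preceq V$ if $\E\varphi(U)\le\E\varphi(V)$ for all convex $\varphi$.

\begin{theorem}[Entropy Decomposition]\label{thm:dec}
Let $Z$ be a finite sum of independent symmetric random variables with values in $[-1,1]$. Suppose that the law of $V$ has relative entropy $h<\infty$ with respect to the law of $Z$. Then $V=V^1+V^2+V^3$, where the three terms are functions of $V$ and
$$V^1\preceq240Z,\qquad |V^2|\le8,\quad \E|V^2|\le8h,\qquad \E\Lambda_Z^*(V^3/3)\le2h.$$
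\end{theorem}

The second tool chooses the order of disclosure. Below, $I(\cdot\,;\cdot)$ is mutual information. One may think of $\tau$ as the price of a unit of information, which falls as time passes.

\begin{theorem}[Revealing a Random Set]\label{thm:rev}
Let $\Y$ be a random subset of a finite set $\Omega$, with values in a family $\mathscr F$. For $e\in\Omega$, let $Q_e:(0,\infty)\to(0,\infty)$ be concave, increasing and unbounded. From $\Y$ and independent coin flips one can construct random variables $O_\tau$ for $\tau\in2^{\mathbb Z}$, and $\tau_e\in2^{\mathbb Z}$, $r_e\ge1$ for $e\in\Omega$, each taking finitely many values, such that
\begin{itemize}
\item[$\mathrm{(a)}$] $O_\tau$ determines $O_{2\tau}$ and the set $\{e\in\Y:\tau_e=\tau\}$;
\item[$\mathrm{(b)}$] $\tau_e\ge Q_e(r_e)/r_e$ for every $e$;
\item[$\mathrm{(c)}$] with $(E_e)$ independent standard exponential variables,
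$$\sum_\tau\tau\,I(\Y;O_\tau)+\E\sum_{e\in\Y}Q_e(r_e)\le C\,\E\max_{F\in\mathscr F}\sum_{e\in F}Q_e(2+E_e).$$
\end{itemize}
\end{theorem}

Several ideas are borrowed. Applying a one-dimensional entropy inequality conditionally, one variable at a time, is Marton's method \cite{marton}, and Theorem \ref{thm:dec} is related to the weak transport inequalities of \cite{grst}. The proof of Theorem \ref{thm:rev} hides $\Y$ in independent noise, as in the proof of the spread lemma in \cite{mnsz}. Splitting a bilinear form by the sizes of the coordinates goes back to Kahn and Szemer\'edi \cite{fks}, and the entropy of level sets is central in \cite{tikhomirov}. Small coordinates are handled by chaining on a product, as in \cite{allpt,ls1}.

\subsection*{Notations}
The letter $C$ and the symbols $\lesssim,\gtrsim,\asymp$ involve absolute constants only. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $A_i$ is the $i$-th row of $A$. The non-increasing rearrangement of $(|y_i|)$ is $y^*$. We put $[t]_b:=\operatorname{sign}(t)\min\{|t|,b\}$, and scalar functions act on vectors coordinatewise. With or without subscripts, $\xi$, $\epsilon$ and $E$ denote independent copies of an entry of $A$, of a random sign and of a standard exponential variable. The standard facts (F1)--(F5) are stated in Appendix \ref{app}.

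\subsection*{Organization}
Sections \ref{sec:dec} and \ref{sec:rev} prove the two tools. Section \ref{sec:main} proves Theorems \ref{thm:main} and \ref{thm:dev} and shows that the additive term is needed. Section \ref{sec:app} contains the applications, and Section \ref{sec:conc} concludes.

\section{Entropy Decomposition}\label{sec:dec}
Multiplying $Z$ by a constant has roughly the effect of taking the square root of its tail probabilities. Hence a change of law can be absorbed into a multiple of $Z$ even where its density is large. Where the density is too large for this, it costs a definite amount of entropy.

\subsection*{Proof of Theorem \ref{thm:dec}}
Let $\mu$ be the law of $Z$, let $\rho$ be the density of the law of $V$ with respect to $\mu$, and put $G(z):=\P(|Z|\ge|z|)$. Define
$$R_2:=\{|z|\le4,\ \rho(z)>e^2\},\qquad R_3:=\{|z|>4,\ \rho(z)>e^2G(z)^{-1/2}\},$$
and let $R_1$ be the rest of the line. With $U_k:=V\mathbf 1_{\{V\in R_k\}}$, set
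$$V^1:=U_1-\E U_1,\qquad V^2:=U_2-\E U_2,\qquad V^3:=U_3-\E U_3+\E V.$$

\step{Step 1: The parts paid for by entropy}
The integrand in $h=\int(\rho\log\rho-\rho+1)\,d\mu$ is non-negative, so
$$\E\big[(\log\rho(V)-1)\mathbf 1_{\{V\in R_2\cup R_3\}}\big]\le h.$$
In particular $\P(V\in R_2)\le h$, which gives the claims about $V^2$. Chernoff's bound reads $G\le2e^{-\Lambda_Z^*}$. Thus on $R_3$ we have $\Lambda_Z^*\le\log(2/G)\le2(\log\rho-1)$, and $\E\Lambda_Z^*(U_3)\le2h$. The variational formula for relative entropy gives $\lambda\E V\le h+\Lambda_Z(\lambda)$ for all $\lambda$, that is, $\Lambda_Z^*(\E V)\le h$. As $\Lambda_Z^*$ is even and convex,
$$\E\Lambda_Z^*(V^3/3)\le\tfrac13(2h+2h+h)\le2h.$$

\step{Step 2: The dominated part}
We have $\P(G(Z)\le s)\le s$ for all $s\geq 0$, so $\int_{|z|\ge u}G^{-1/2}d\mu\le2G(u)^{1/2}$. For $u\ge4$, fact (F2) gives $G(u)\le4G(u/3)^2$. Hence for $t>0$,
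$$\P(|U_1|\ge t)\le e^2G(t)+2e^2G(t\vee4)^{1/2}\le40\,\P(3|Z|\ge t).$$
If $\delta$ is an independent Bernoulli$(1/40)$ variable, then $|\delta U_1|$ is stochastically dominated by $3|Z|$. For convex $\varphi$, the function $t\mapsto\E\varphi(\epsilon t)$ is non-decreasing on $[0,\infty)$. Symmetrization and Jensen's inequality now yield
$$V^1\preceq2\epsilon U_1\preceq80\,\epsilon\delta U_1\preceq240Z.$$
This proves the theorem.\hfill$\square$

\medskip
The same property of sums shows that Chernoff's bound is nearly sharp. For $r>0$ define
$$q_Z(r):=\inf_{\lambda>0}\frac{\Lambda_Z(\lambda)+r}{\lambda},\qquad t_Z(r):=\min\{t\ge0:\P(|Z|>t)\le e^{-r}\}.$$
For symmetric $Z$, the function $q_Z$ is non-negative, concave and non-decreasing. Also $t_Z(E)$ has the law of $|Z|$.

\begin{lemma}\label{lem:chernoff}
Let $Z$ be a finite sum of independent symmetric variables bounded by $c>0$. Then $q_Z(r)\le16\,(t_Z(r)+c)$ for all $r\ge3$.
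\end{lemma}
\begin{proof}
Let $u:=t_Z(r)+c$. Iterating (F2) gives $\P(|Z|>2^ku-c)\le(4e^{-r})^{2^k}\le e^{-r2^{k-1}}$ for $k\ge0$. With $\lambda:=r/(8u)$ we obtain
$$\E e^{\lambda Z}\le e^{r/8}+\sum_{k\ge0}e^{r2^{k-2}-r2^{k-1}}\le e^{r/8}+1\le e^r.$$
Therefore $q_Z(r)\le2r/\lambda=16u$.
\end{proof}

\section{Revealing a Random Set}\label{sec:rev}
We tell the observer whether $e\in\Y$ only when a positive answer would not be very surprising. Until then, positive answers are hidden among false ones. If $\Y$ stays hidden for a long time, pure noise must correlate well with some member of $\mathscr F$.

\subsection*{Proof of Theorem \ref{thm:rev}}
We may assume that $\mathscr F$ contains a non-empty set. The expectation $\Gamma$ on the right side of (c) is then positive.

\step{Step 1: The tests}
Fix a large integer $N$. For $0\le k\le N$, define $r_{ek}$ by $Q_e(r_{ek})=2^kQ_e(1)$, and let $\tau_{ek}$ be the least element of $2^{\mathbb Z}$ that is at least $Q_e(r_{ek})/r_{ek}$. By concavity $Q_e(r)/r$ is non-increasing. Hence $r_{e0}=1$, $r_{e,k+1}\ge2r_{ek}$ and $\tau_{e,k+1}\le\tau_{ek}$.

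List the pairs $(e,k)$ by decreasing $\tau_{ek}$, breaking ties by increasing $k$ and then arbitrarily. Initially all elements are open. At the pair $(e,k)$, do nothing if $e$ is closed. Otherwise let $\pi$ be the conditional probability that $e\in\Y$, given all earlier answers, and perform one of two tests.
\begin{itemize}
\item If $\pi\ge\exp(-r_{ek})$ or $k=N$, the test is \emph{exact}. Answer $\mathbf 1_{\{e\in\Y\}}$, close $e$, and set $r_e:=r_{ek}$ and $\tau_e:=\tau_{ek}$.
\item Otherwise the test is \emph{noisy}. Answer $1$ if $e\in\Y$. If $e\notin\Y$, answer with an independent Bernoulli variable of mean $\exp(-r_{ek})$.
\end{itemize}
Let $O_\tau$ be the list of answers to the tests with $\tau_{ek}\ge\tau$. The type of each test is determined by the earlier answers, so (a) and (b) hold.

\step{Step 2: Bounding the information}
Condition on the earlier answers and write $r=r_{ek}$. The information about $\Y$ in a noisy answer is at most the mean relative entropy of its conditional law with respect to Bernoulli$(e^{-r})$, which is $\pi r$. An exact answer carries at most $\pi(1+\log(1/\pi))$. This is at most $2\pi r$ if $\pi\ge e^{-r}$, and at most $2\pi r+e^{-r}$ in all cases. Since $\sum_{\tau\le\tau_{ek}}\tau\le4Q_e(r_{ek})/r_{ek}$, the chain rule gives
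$$\sum_\tau\tau I(\Y;O_\tau)\le8\sum_{e,k}Q_e(r_{ek})\,\P(e\in\Y,\ r_e\ge r_{ek})+4\sum_eQ_e(1)\exp(-2^N).$$
The values $Q_e(r_{ek})$ double with $k$. For large $N$ the right side is therefore at most $16\,\E\sum_{e\in\Y}Q_e(r_e)+\Gamma$.

\step{Step 3: Comparison with pure noise}
Let $\eta_{ek}$ be the indicator that a noisy test is performed at $(e,k)$ and answers $1$. Put $\rho_e(\eta):=1\vee\max_kr_{ek}\eta_{ek}$. If $e\in\Y$ is closed at a level $k\ge1$, then $\eta_{e,k-1}=1$. Consequently
$$\sum_{e\in\Y}Q_e(r_e)\le2\max_{F\in\mathscr F}\sum_{e\in F}Q_e(\rho_e(\eta)).$$
Given the earlier answers, $\eta_{ek}=1$ has probability at most $2\exp(-r_{ek})$. So $\eta$ is stochastically dominated by an array $\bar\eta$ of independent Bernoulli variables with these means. The variables $\rho_e(\bar\eta)$ are independent, and for $t\ge2$,
$$\P(\rho_e(\bar\eta)>t)\le\sum_{l\ge0}2\exp(-2^lt)\le\exp(2-t)=\P(2+E>t).$$
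Hence $\E\sum_{e\in\Y}Q_e(r_e)\le2\Gamma$, and (c) follows.\hfill$\square$

\medskip
We will use Theorem \ref{thm:rev} with elements that record a coordinate together with its dyadic size. The next lemma removes the resulting independence between sizes.

\begin{lemma}\label{lem:merge}
Let $U_i$ and $U_{ib}$ be i.i.d.\ copies of an integrable variable $U\ge0$. Let $\mathscr B$ be a finite set of vectors $(b_i)_{i\le m}$ with entries in $\{0\}\cup2^{\mathbb Z}$. Then
$$\E\max_{\mathscr B}\sum_ib_iU_{ib_i}\le3\,\E\max_{\mathscr B}\sum_ib_iU_i.$$
\end{lemma}
\begin{proof}
We replace one index $i$ at a time. It suffices to show $\E\max(f+b_iU_{ib_i})\le\E\max(f+3b_iU)$ for a fixed $f:\mathscr B\to\R$ with $\max f=0$. For each value $b>0$ taken by $b_i$, write $\max\{f:b_i=b\}=-b\lambda_b$. The left side is at most $\sum_bb\,\E(U-\lambda_b)_+$. The maximum on the right is non-negative, and it is at least $2bU$ whenever $\lambda_b\le U$. Since the values $b$ are distinct powers of two, it is at least $\sum_bbU\mathbf 1_{\{\lambda_b\le U\}}$.
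\end{proof}

\section{Random Matrices on Pairs of Sets}\label{sec:main}
We treat small coordinates in Section \ref{sec:small} and large ones in Section \ref{sec:large}. In both we make the following assumptions, which are removed in Section \ref{sec:proof}.
\begin{itemize}
\item[(H1)] The entries are symmetric, $|\xi|\le1$, and $p:=\E\xi^2>0$.
\item[(H2)] $S$ and $T$ are finite subsets of the Euclidean unit balls. The non-zero coordinates of their elements exceed $1/(mn)$ in absolute value.
\item[(H3)] There are non-increasing vectors $\bar y\in\R_+^m$ and $\bar x\in\R_+^n$ of Euclidean norm at most $3$ such that $y^*\le\bar y$ for all $y\in S$ and $x^*\le\bar x$ for all $x\in T$.
\end{itemize}
Put
$$\overline W:=\E\max_{x\in T}|\inp{\bar y}{Ax}|+\E\max_{y\in S}|\inp y{A\bar x}|,\qquad N:=\lceil L/p\rceil.$$
Let $\beta$ be the element of $2^{\mathbb Z}$ in $[2\bar y_N,4\bar y_N)$, or $\beta:=0$ if $N>m$ or $\bar y_N=0$. Define $\alpha$ from $\bar x$ in the same way. Each $y\in S$ has fewer than $N$ coordinates with $|y_i|>\beta/2$, and $\bar x_N\le3/\sqrt N$ if $N\le n$. Thus
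\begin{equation}\label{eq:few}
\sum_{i:\,|y_i|>\beta/2}|y_i|\le\sqrt{L/p}\quad(y\in S),\qquad \alpha\le12\sqrt p.
\end{equation}

\subsection{Small Coordinates}\label{sec:small}
The thresholds are chosen so that sums with clipped coefficients behave like Gaussian variables down to probability $e^{-L}$.

\begin{lemma}\label{lem:small}
Under {\rm(H1)--(H3)}, $\ \E\max_{y\in S,\,x\in T}|\inp{[y]_\beta}{A[x]_\alpha}|\lesssim\overline W+1$.
\end{lemma}
\begin{proof}
We may assume $\alpha,\beta>0$. Put $\sigma:=\sqrt p\,\|[\bar y]_\beta\|_2$ and $\sigma':=\sqrt p\,\|[\bar x]_\alpha\|_2$. The first $N$ coordinates of $\bar y$ exceed $\beta/4$, so $\beta\le4\sigma/\sqrt L$. Likewise $\alpha\le4\sigma'/\sqrt L$. By Bernstein's inequality, the process satisfies the hypothesis of (F4) on $S\times T$ with constant multiples of the distances
$$d_2=\sigma\|x-x'\|_2+\sigma'\|y-y'\|_2,\qquad d_1=\beta\|x-x'\|_\infty+\alpha\|y-y'\|_\infty.$$
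Its value at a single point has variance at most $1$. Hence (F4) bounds the expectation in the lemma by $C[\sigma w(T)+\sigma'w(S)+1]$. By symmetry, it remains to prove $\sigma w(T)\lesssim\overline W+1$.

Let $Z:=\sum_i[\bar y_i]_\beta\,\xi_i$. Since $\Lambda_\xi(u)\ge pu^2/4$ for $|u|\le1$, we have $\Lambda_Z(\lambda)\ge\sigma^2\lambda^2/4$ for $0<\lambda\le1/\beta$. For larger $\lambda$, convexity gives $\Lambda_Z(\lambda)/\lambda\ge\sigma^2/(4\beta)\ge\sigma\sqrt L/16$. So $q_Z(r)\ge\sigma\sqrt{r\wedge L}/16$, and Lemma \ref{lem:chernoff} yields
$$\sigma\sqrt{r\wedge L}\lesssim t_Z(r)+\sigma\qquad(r>0).$$
Now $g_1^2$ is stochastically dominated by $2E$. Therefore $\sigma|[g_1]_{2\sqrt L}|$ is stochastically dominated by $C(|Z|+\sigma)$. Also $\E\|g-[g]_{2\sqrt L}\|_2\le1$, and $\E|Z|\gtrsim\sigma$ because $\E Z^4\le19\sigma^4$. Let $Z_j$ be independent copies of $Z$. By (F1) and Jensen's inequality,
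$$\sigma w(T)\lesssim\E\max_{x\in T}\Big|\sum_j\epsilon_j(|Z_j|+\sigma)x_j\Big|+1\lesssim\E\max_{x\in T}\Big|\sum_jZ_jx_j\Big|+1\le\overline W+1.$$
This completes the proof.
\end{proof}

\subsection{Large Coordinates}\label{sec:large}
This is the main part of the argument. For $b\in2^{\mathbb Z}$, let $J_b(y):=\{i:b/2<|y_i|\le b\}$. Let $\mathcal D$ be the set of $b>\beta$ such that $J_b(y)\ne\emptyset$ for some $y\in S$. By (H2), $|\mathcal D|\le2L$.

\begin{lemma}\label{lem:large}
Assume {\rm(H1)--(H3)}. For $b\in\mathcal D$, let $\phi_b:\R\to\R$ be $b$-Lipschitz with $|\phi_b(u)|\le b\,|[u]_{b\vee\alpha}|$. Then
$$\E\max_{y\in S,\,x\in T}\sum_{b\in\mathcal D}\sum_{i\in J_b(y)}|\inp{A_i}{\phi_b(x)}|\lesssim\overline W+\sqrt L.$$
\end{lemma}
\begin{proof}
Let $(X,Y)$ be a maximizing pair, chosen as a function of $A$. For $i\in J_b(Y)$, let $s_i\in\{\pm1\}$ be the sign of $\inp{A_i}{\phi_b(X)}$.

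\step{Step 1: Revealing the maximizer}
Apply Theorem \ref{thm:rev} with $\Omega:=\{1,\dots,m\}\times\mathcal D\times\{\pm1\}$ and
$$\Y:=\{(i,b,s_i):b\in\mathcal D,\ i\in J_b(Y)\},$$
taking $\mathscr F$ to be the range of $\Y$. To an element $(i,b,s)$ we attach the function
$$Q_b(r):=b\,q_{Z_b}(r)+\frac{b^2r}{\sqrt L},\qquad\text{where }\ Z_b:=\sum_j[\bar x_j]_{b\vee\alpha}\,\xi_j.$$
Let $\Gamma$ be the expectation on the right side of part (c). Group the rows into disjoint blocks, and sum each column over each block:
$$J_{\tau b}:=\{i\in J_b(Y):\tau_{(i,b,s_i)}=\tau\},\qquad V_{\tau bj}:=\sum_{i\in J_{\tau b}}s_iA_{ij}.$$
Only finitely many values of $\tau$ can occur. The maximum in the lemma equals $\sum_{\tau,b,j}V_{\tau bj}\phi_b(X_j)$.

\step{Step 2: Decomposing the block sums}
Order the triples $(\tau,b,j)$ by decreasing $\tau$, then by $b$, then by $j$. Let $\mathcal F_{\tau bj}$ be generated by $O_\tau$ and all earlier block sums. These $\sigma$-algebras increase, and $J_{\tau b}$ is determined by $O_\tau$. Let $h_{\tau bj}$ be the relative entropy of the conditional law of $V_{\tau bj}$ given $\mathcal F_{\tau bj}$, with respect to the law of a sum of $|J_{\tau b}|$ copies of $\xi$. We claim that for every $\tau$,
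\begin{equation}\label{eq:chain}
\sum_{b,j}\E h_{\tau bj}\le I(A;O_\tau)\le I(\Y;O_\tau).
\end{equation}
Fix a value $o$ of $O_\tau$. It fixes all blocks $J_{\tau'b}$ with $\tau'\ge\tau$, and their signs. Under the unconditioned law of $A$, the sums formed with these fixed blocks and signs are independent, since they use disjoint entries. By symmetry of $\xi$, they have the reference laws above. The chain rule and data processing now show that $\sum_{b,j}\E[h_{\tau bj}\mid O_\tau=o]$ is at most the relative entropy of the law of $A$ given $O_\tau=o$ with respect to the law of $A$. Averaging over $o$ gives the first inequality. The second holds because $O_\tau$ depends on $A$ only through $\Y$.

Apply Theorem \ref{thm:dec} to $V_{\tau bj}$ conditionally on $\mathcal F_{\tau bj}$. The decomposition is explicit in terms of the conditional density, so it is measurable. It remains to bound the expectations of
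$$\Sigma_k:=\sum_{\tau,b,j}V^k_{\tau bj}\,\phi_b(X_j),\qquad k=1,2,3.$$

\step{Step 3: Bound for $\Sigma_1$}
For $v:T\to\R$ and non-negative integers $\mathbf k=(k_b)_{b\in\mathcal D}$, define
$$\Psi(v,\mathbf k):=\E\max_{x\in T}\Big[v(x)+240\sum_{b\in\mathcal D}\sum_{i\le k_b}\sum_j\xi_{bij}\phi_b(x_j)\Big].$$
Start with $v=0$ and $k_b=\#\{i:\bar y_i>b/2\}$, and go through the blocks in order. At the block $(\tau,b)$, add $\sum_jV^1_{\tau bj}\phi_b(x_j)$ to $v(x)$ and subtract $|J_{\tau b}|$ from $k_b$. By (H3), $k_b$ never becomes negative.

No update increases $\E\Psi(v,\mathbf k)$. Indeed, the old state and $|J_{\tau b}|$ are $\mathcal F_{\tau b1}$-measurable. In the updated expression, replace $V^1_{\tau bj}$ by $240$ times a sum of $|J_{\tau b}|$ fresh copies of $\xi$, successively for $j=n,\dots,1$. The expression is convex in the variable being replaced. Conditionally on $\mathcal F_{\tau bj}$, Theorem \ref{thm:dec} shows that each replacement can only increase the expectation. The last replacement restores the old value of $\E\Psi$.

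By Jensen's inequality, the final value of $\Psi$ is at least $\max_xv(x)\ge\Sigma_1$. Applying (F1) to the initial value, we get
$$\E\Sigma_1\lesssim\E\max_{x\in T}\Big|\sum_{i}\ \sum_{b\in\mathcal D,\ b<2\bar y_i}\ \sum_jb\,\xi_{bij}x_j\Big|.$$
For each $i$, the $l$-th largest $b$ in this sum is at most $2^{2-l}\bar y_i$. Grouping the terms by $l\ge1$ and using (F1) again gives $\E\Sigma_1\lesssim\overline W$.

\step{Step 4: Bounds for $\Sigma_2$ and $\Sigma_3$}
Empty blocks contribute nothing. By Theorem \ref{thm:rev}(b), a non-empty block has $\tau\ge b^2/\sqrt L$. Since $|V^2_{\tau bj}|\le8$,
$$|V^2_{\tau bj}\phi_b(X_j)|\le\tau|V^2_{\tau bj}|+8\,(b|X_j|-\tau)_+.$$
For $u>0$, summation over dyadic $b$ and $\tau$ gives
$$\sum_b\sum_{\tau\ge b^2/\sqrt L}(bu-\tau)_+\le\sum_{b<u\sqrt L}bu\Big(1+\log_2\frac{u\sqrt L}{b}\Big)\le6\sqrt L\,u^2.$$
Since $\|X\|_2\le1$, inequality \eqref{eq:chain} and Theorem \ref{thm:rev}(c) imply $\E\Sigma_2\lesssim\Gamma+\sqrt L$.

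Next, the definition of the Legendre transform gives
$$V^3_{\tau bj}\phi_b(X_j)\le3\tau\Big[\big(|J_{\tau b}|\Lambda_\xi\big)^*(V^3_{\tau bj}/3)+|J_{\tau b}|\,\Lambda_\xi(\phi_b(X_j)/\tau)\Big].$$
The function $\Lambda_\xi$ is even and increases on $[0,\infty)$. So (H3) implies $\sum_j\Lambda_\xi(\phi_b(X_j)/\tau)\le\Lambda_{Z_b}(b/\tau)$. We also have
$$\tau\Lambda_{Z_b}(b/\tau)\le Q_b(r)\qquad\text{whenever }\ \tau\ge Q_b(r)/r.$$
To see this, choose $\lambda>0$ with $b(\Lambda_{Z_b}(\lambda)+r)/\lambda\le Q_b(r)$. Then $\lambda\ge b/\tau$, and $\Lambda_{Z_b}(u)/u$ is non-decreasing in $u$. Combining these bounds with \eqref{eq:chain} and Theorem \ref{thm:rev}, we obtain
$$\E\Sigma_3\le6\sum_\tau\tau I(\Y;O_\tau)+3\,\E\sum_{e\in\Y}Q_e(r_e)\lesssim\Gamma.$$

\step{Step 5: Bound for $\Gamma$}
Let $Z:=\sum_j\bar x_j\xi_j$. By (F1), $\P(|Z_b|>t)\le2\P(|Z|>t)$, so $t_{Z_b}(r-1)\le t_Z(r)$. Take $r:=E\vee4$, for which $2+E\le2(r-1)$. Chebyshev's inequality gives $t_Z(4)\lesssim\sqrt p$. By concavity, Lemma \ref{lem:chernoff} and \eqref{eq:few},
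$$q_{Z_b}(2+E)\le2q_{Z_b}(r-1)\lesssim t_Z(E)+\sqrt p+b.$$
Summing over both signs, we get
$$\Gamma\lesssim\E\max_{y\in S}\sum_{b\in\mathcal D}\sum_{i\in J_b(y)}\Big[b\,t_Z(E_{ib})+b\sqrt p+b^2+\frac{b^2E_{ib}}{\sqrt L}\Big].$$
Here $b<2|y_i|$ and $|y_i|>\beta$. By \eqref{eq:few} and $\E\max_{i,b}E_{ib}\lesssim L$, the last three terms contribute at most $C\sqrt L$.

For the first term, let $\zeta:=A\bar x$, whose coordinates are independent copies of $Z$. Let $\chi(t):=(|t|-\beta/2)_+$, so that $b\le4\chi(y_i)$ for $i\in J_b(y)$ and $b\in\mathcal D$. By Lemma \ref{lem:merge}, the first term contributes at most $12\,\E\max_y\sum_i\chi(y_i)|\zeta_i|$. Centering and symmetrizing,
$$\E\max_{y\in S}\sum_i\chi(y_i)|\zeta_i|\le\E|Z|\max_{y\in S}\sum_i\chi(y_i)+2\,\E\max_{y\in S}\Big|\sum_i\chi(y_i)\zeta_i\Big|\le3\sqrt L+4\overline W,$$
by \eqref{eq:few} and (F1). Hence $\Gamma\lesssim\overline W+\sqrt L$, and the lemma follows.
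\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Only the upper bound needs proof. We may assume that $M>0$ and that $S,T$ are finite sets of radius $1$.

\step{Step 1: Bounded symmetric entries}
We have $\P(\max|A_{ij}|>2M)\le1/4$. Consider the disjoint events on which exactly one entry exceeds $2M$ in absolute value. They show that $\frac34mn\,\E\xi^2\mathbf 1_{\{|\xi|>2M\}}\le M^2$. Let $A^\flat$ have the entries $A_{ij}\mathbf 1_{\{|A_{ij}|\le2M\}}$, minus their mean. Then
\begin{equation}\label{eq:trunc}
|A^\flat_{ij}|\le4M,\qquad \E\|A-A^\flat\|_F^2\le\tfrac43M^2.
\end{equation}
Replacing $A$ by $A^\flat$ changes $\E\|A\|_{S,T}$ and $W_A(S,T)$ by at most $4M$. Multiplying the entries by independent signs changes them by at most a factor $2$. After dividing by $4M$, we may therefore assume (H1), the zero matrix being trivial. We must show that $\E\|A\|_{S,T}\lesssim W_A(S,T)+\sqrt L$.

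\step{Step 2: Fixing the rearrangements}
Now $\|A\|\le\sqrt{mn}$. Setting all coordinates of absolute value at most $1/(mn)$ to zero changes $\inp y{Ax}$ by at most $2$. So we may assume (H2).

Classify the vectors $y$ by the sequence of numbers $\lceil\log_2\#\{i:|y_i|>b/2\}\rceil$, where $b$ runs over the dyadic numbers in $(1/(mn),1]$ and $\log_20=-\infty$. The sequence is monotone, and both its length and its range have size at most $CL$. So there are at most $e^{CL}$ classes. Two vectors $y,y'$ of the same class have counts within a factor $2$ of each other, which implies
\begin{equation}\label{eq:class}
y_i^*\le\bar y_i:=2\,(y')^*_{\lceil i/2\rceil}\qquad(1\le i\le m).
\end{equation}
Classify $T$ in the same way. Each pair of classes $S'\subset S$, $T'\subset T$ then satisfies (H3), with $\bar y$ and $\bar x$ built from one member of each class. Separating odd and even indices shows that $\overline W\le4W_A(S,T)$. Each $\|A\|_{S',T'}$ is a convex $1$-Lipschitz function of $A$, so by (F3),
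$$\E\|A\|_{S,T}\le\max_{S',T'}\E\|A\|_{S',T'}+C\sqrt L.$$
It remains to prove $\E\|A\|_{S,T}\lesssim\overline W+\sqrt L$ under (H1)--(H3).

\step{Step 3: Splitting the product}
Put $\delta_b(t):=[t]_b-[t]_{b/2}$. For $|t|\le1$ we have $t=[t]_\beta+\sum_{\beta<b\le1}\delta_b(t)$, where $b$ is dyadic. Expanding $u$ in the same way with threshold $\alpha$, we get for $|t|,|u|\le1$,
$$tu=[t]_\beta[u]_\alpha+\sum_{\beta<b\le1}\delta_b(t)\,[u]_{b\vee\alpha}+\sum_{\alpha<a\le1}\delta_a(u)\,[t]_{(a/2)\vee\beta}.$$
Taking $t=y_i$ and $u=x_j$ splits $\inp y{Ax}$ into three sums. Lemma \ref{lem:small} bounds the first.

Call the second term $\Phi(t,u)$. It vanishes for $|t|\le\beta$. If $b>\beta$ and $b/2<|t|\le b$, then $\operatorname{sign}(t)\Phi(t,\cdot)$ is a convex combination of $\Phi(b/2,\cdot)$ and $\Phi(b,\cdot)$. Hence
$$\Big|\sum_{i,j}A_{ij}\Phi(y_i,x_j)\Big|\le\sum_{b\in\mathcal D}\sum_{i\in J_b(y)}\Big(|\inp{A_i}{\Phi(b/2,x)}|+|\inp{A_i}{\Phi(b,x)}|\Big).$$
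Since $\Phi(b,u)=\sum_{\beta<b'\le b}\frac{b'}2[u]_{b'\vee\alpha}$, both families of functions satisfy the hypotheses of Lemma \ref{lem:large}. The third term is bounded in the same way, with $A^T$ in place of $A$ and the roles of $S$ and $T$ exchanged.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:dev}}
Normalize so that $\|B\|=\rad(T)=1$, and write $f:=\|B\|_F\le\sqrt m$. First assume $|A_{ij}|\le M_\infty$. Let $\ell:=L+u^2$ and $\Theta:=w_A(T)+M_\infty\sqrt\ell$. We show that the supremum has $L_\ell$ norm at most $C\Theta$. The tail bound then follows from Markov's inequality.

\step{Step 1: Short vectors}
Apply Theorem \ref{thm:main} with $S=\{B^Tz:\|z\|_2\le1\}$, followed by (F3). For every $T'$ in the unit ball, this gives
$$\Big\|\sup_{x\in T'}\|BAx\|_2\Big\|_{L_\ell}\lesssim f\rad(T')+w_A(T')+M_\infty\sqrt\ell.$$
This settles the vectors $x\in T$ with $f\|x\|_2\le\Theta$. Let $T_+$ be the set of the other vectors. We may assume that it is non-empty, so $1\le\Theta<f$. The set $\{x/\|x\|_2:x\in T_+\}$ has width at most $(f/\Theta)w_A(T)\le f$. Thus
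$$R(A):=\sup_{x\in T_+}\frac{\|BAx\|_2}{\|x\|_2}\qquad\text{satisfies}\qquad\|R(A)\|_{L_\ell}\lesssim f.$$

\step{Step 2: Decoupling}
Let $v_j$ be the columns of $BA$. For $x\in T_+$,
$$f\,\big|\|BAx\|_2-f\|x\|_2\big|\le\max_j\big|\|v_j\|_2^2-f^2\big|+\frac1{\|x\|_2}\Big|\sum_{j\ne k}x_jx_k\inp{v_j}{v_k}\Big|.$$
Since $\E\|v_j\|_2^2=f^2$, fact (F3) shows that $\max_j|\|v_j\|_2-f|$ has $L_{2\ell}$ norm at most $C\Theta$. So the first term has $L_\ell$ norm at most $Cf\Theta$.

Split $T_+$ into the shells $T_k:=\{x\in T_+:2^{-k-1}<\|x\|_2\le2^{-k}\}$, of which at most $CL$ are non-empty. Let $A'$ be an independent copy of $A$, and put $S_k:=2^kB^TBA'T_k$. By (F5), the supremum of the second term has $L_\ell$ norm at most $8\,\big\|\max_k\|A\|_{S_k,T_k}\big\|_{L_\ell}$.

\step{Step 3: Chevet's inequality for the random sets}
Condition on $A'$, and note that $\rad(S_k)\le R(A')$. By Theorem \ref{thm:main} and (F3), the conditional $L_\ell$ norm of $\max_k\|A\|_{S_k,T_k}$ is at most
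$$C\Big[\Theta R(A')+\sup_{\|z\|_2\le1}G_z(A')\Big],\qquad G_z(A'):=\E_A\sup_{x\in T}|\inp{B^TBAz}{A'x}|.$$
The classification leading to \eqref{eq:class} provides a set $\mathcal P$ of at most $e^{CL}$ vectors of norm at most $4$, such that every $z$ in the unit ball has $z^*\le\bar z$ for some $\bar z\in\mathcal P$. (Add $1/(mn)$ to each coordinate to account for the very small entries.) Then $G_z\le4G_{\bar z}$ by (F1), since the columns of $A$ are i.i.d.

We have $\E\|B^TBA\bar z\|_2\le4f$. Hence each $G_{\bar z}$ is a convex $4f$-Lipschitz function of $A'$, with mean at most $4fw_A(T)$. By (F3), $\|\sup_zG_z\|_{L_\ell}\lesssim f\Theta$. This finishes the bounded case.

\step{Step 4: Unbounded entries}
Let $\sigma^2$ be the variance of the entries of $A^\flat$. By \eqref{eq:trunc}, $|1-\sigma|\le2M/\sqrt{mn}$. Replacing $A$ by $A^\flat$ and $f$ by $\sigma f$ therefore changes the expected supremum and the width by at most $CM$. If $\sigma=0$ we are done. Otherwise apply the bounded case to $A^\flat/\sigma$ with $u=0$, and multiply by $\sigma$.\hfill$\square$

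\subsection{An Example for the Additive Term}
\begin{prop}\label{prop:lower}
There is no constant $C$ for which Theorem \ref{thm:main} holds with $\sqrt L$ replaced by a quantity that is $o(\sqrt L)$.
\end{prop}
\begin{proof}
Fix $0<\delta\le1/8$. Let $m=n\to\infty$, and let $S=T$ be the Euclidean unit ball. Let each entry be a random sign with probability $p=\delta\log(n)/n$ and zero otherwise. Then $M\le1$ and $W_A(S,T)\le2\sqrt{\delta\log n}$.

Put $k:=\lfloor\log n/(2\log(1/\delta))\rfloor$. A row has exactly $k$ non-zero entries with probability at least $(np/k)^k(1-p)^n\ge\delta^kn^{-2\delta}\ge n^{-3/4}$. The $n$ rows are independent, so $\E\|A\|\ge(1-o(1))\sqrt k$. The improved inequality would give $(2\log(1/\delta))^{-1/2}\le2C\sqrt\delta$, which fails for small $\delta$.
\end{proof}

\section{Applications}\label{sec:app}
\subsection{Operator Norms without Moment Regularity}
Lata{\l}a and Strzelecka \cite{ls2} determined the expected norms of an i.i.d.\ matrix between $\ell_p$ spaces, up to constants that depend on $\sup_{r\ge1}\|\xi\|_{L_{2r}}/\|\xi\|_{L_r}$. This ratio is large for sparse entries. In the following range their formula holds with absolute constants, up to the additive term. A prime denotes the conjugate exponent.

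\begin{corollary}
Let $A$ have i.i.d.\ mean zero entries bounded by $1$, and let $2\le q,r\le L$. Then
$$\E\|A\|_{\ell_{r'}^n\to\ell_q^m}+\sqrt L\asymp m^{1/q}\sup_{\|x\|_{r'}\le1}\Big\|\sum_jx_j\xi_j\Big\|_{L_q}+n^{1/r}\sup_{\|y\|_{q'}\le1}\Big\|\sum_iy_i\xi_i\Big\|_{L_r}+\sqrt L.$$
\end{corollary}
\begin{proof}
Let $S$ and $T$ be the unit balls of $\ell_{q'}^m$ and $\ell_{r'}^n$. Both have radius $1$. For $x\in T$ we have $(\E\|Ax\|_q^q)^{1/q}=m^{1/q}\|\sum_jx_j\xi_j\|_{L_q}$, and by (F3) this differs from $\E\|Ax\|_q$ by at most $C\sqrt q$. The same holds for $A^Ty$. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Edge Discrepancy for 0-1 Matrices}
Consider a random bipartite graph with sides of sizes $m$ and $n$ and edge probability $p$. For vertex sets $U$ and $V$ on opposite sides, let $e(U,V)$ count the edges between them, and put $\Delta(U,V):=\big|e(U,V)-p|U||V|\big|$. Apply Theorem \ref{thm:main} to the centered adjacency matrix and to indicator vectors.

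\begin{corollary}
Let $\mathcal U$ and $\mathcal V$ be arbitrary families of sets of sizes at most $k$ and $k'$. Uniformly in $p$,
$$\E\max_{U\in\mathcal U,\,V\in\mathcal V}\Delta(U,V)\lesssim\max_{U\in\mathcal U}\E\max_{V\in\mathcal V}\Delta(U,V)+\max_{V\in\mathcal V}\E\max_{U\in\mathcal U}\Delta(U,V)+\sqrt{kk'L}.$$
\end{corollary}

\subsection{Singular Values of Products}\label{sec:products}
\begin{corollary}
Let $A$ and $B$ be as in Theorem \ref{thm:dev}, and let $D\in\R^{n\times d}$ be fixed. The singular values, padded with zeros if necessary, satisfy
$$\E\max_{k\le d}\big|s_k(BAD)-\|B\|_F\,s_k(D)\big|\lesssim\|B\|\big(\|D\|_F+M\sqrt L\,\|D\|\big).$$
\end{corollary}
\begin{proof}
Let $T:=\{Dz:\|z\|_2=1\}$. For a unit vector $y$, the random vector $A^Ty$ is isotropic, so $w_A(T)\le\|D\|_F$. Apply Theorem \ref{thm:dev} and the min-max formula for singular values.
\end{proof}

The main term is the Gaussian one for every distribution. If $B=I_m$ and $D$ is an isometry, the corollary gives sparse subspace embeddings of dimension $O((d+M^2L)/\varepsilon^2)$. For that special case, \cite{heidary} achieves better sparsity by fixing the number of non-zero entries in each column.

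\subsection{Low-Rank Recovery from Sparse Measurements}\label{sec:lowrank}
Identify $\R^n$ with the space of $d\times d$ matrices, and let $T_r$ be the set of matrices of rank at most $r$ and Frobenius norm $1$.

\begin{corollary}
Let $m\le d^2$ and $p\ge\log(ed)/d$. Let the entries of $A$ be independent, equal to $\pm p^{-1/2}$ with probability $p/2$ each and zero otherwise. If $\|B\|_F^2/\|B\|^2\ge C\varepsilon^{-2}rd$, then with probability at least $1-e^{-prd}$,
$$1-\varepsilon\le\frac{\|BAx\|_2}{\|B\|_F}\le1+\varepsilon\qquad\text{for all }x\in T_r.$$
\end{corollary}
\begin{proof}
For a unit vector $y$, view $Z:=A^Ty$ as a $d\times d$ matrix. Its entries are i.i.d.\ with mean zero, and $\sup_{x\in T_r}|\inp Zx|\le\sqrt r\,\|Z\|$. By Seginer's theorem \cite{seginer}, $\E\|Z\|$ is at most a constant times the expected largest Euclidean norm of a row or column of $Z$. Each such norm is a convex $1$-Lipschitz function of $A$ with mean at most $\sqrt d$. By (F3),
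$$w_A(T_r)\lesssim\sqrt r\,\big(\sqrt d+\sqrt{\log(ed)/p}\big)\lesssim\sqrt{rd}.$$
Apply Theorem \ref{thm:dev} with $M_\infty=p^{-1/2}$ and $u^2=prd$.
\end{proof}

At the smallest density allowed, each row of $A$ reads about $d\log d$ of the $d^2$ entries, and the Gaussian number $O(rd)$ of rows still suffices. At the same density, \eqref{eq:jlpy} requires order $rd^2/\log d$ rows.

\section{Conclusion}\label{sec:conc}
For a matrix with i.i.d.\ mean zero entries and two arbitrary sets of radius one, we have shown that
$$\E\|A\|_{S,T}+M\sqrt L\asymp W_A(S,T)+M\sqrt L,$$
with constants that do not depend on the distribution. Estimating an operator norm of such a matrix thus reduces, up to an additive term of optimal order, to estimating norms of vectors with i.i.d.\ coordinates. The same reduction gives a matrix deviation inequality in terms of the width $w_A(T)$.

We have not proved a min-max counterpart of Theorem \ref{thm:main}, which would bound $\inf_{x\in T}\|Ax\|$ from below for a non-Euclidean norm. It is also natural to ask how much dependence within rows the theorem can tolerate.

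\appendix
\section{Standard Facts}\label{app}
\begin{itemize}
\item[(F1)] \emph{Symmetrization and contraction} \cite[Lemma 6.3, Theorems 4.4 and 4.12]{lt}. Multiplying independent mean zero random vectors by independent signs changes the expected seminorm of their sum by at most a factor $2$. If $\zeta_i$ are independent symmetric real variables, $v_i$ are vectors and $|c_i|\le1$, then
$$\E\Big\|\sum c_i\zeta_iv_i\Big\|\le\E\Big\|\sum\zeta_iv_i\Big\|,\qquad\P\Big(\Big|\sum c_i\zeta_i\Big|>t\Big)\le2\,\P\Big(\Big|\sum\zeta_i\Big|>t\Big).$$
If the $\varphi_i$ are $1$-Lipschitz with $\varphi_i(0)=0$, then $\E\sup_{u\in U}|\sum\zeta_i\varphi_i(u_i)|\le2\,\E\sup_{u\in U}|\sum\zeta_iu_i|$ for every bounded set $U$.

\item[(F2)] \emph{Hoffmann-J{\o}rgensen's inequality} \cite[Proposition 6.7]{lt}. If $Z$ is a sum of independent symmetric variables bounded by $c$, then $\P(|Z|>2t+c)\le4\,\P(|Z|>t)^2$ for $t\ge0$.

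\item[(F3)] \emph{Convex concentration} \cite{tal96}. Let $A$ have independent entries bounded by $c$, and let $F$ be convex and $1$-Lipschitz for the Frobenius norm. Then $F(A)-\E F(A)$ has sub-Gaussian norm at most $Cc$. Consequently, for $N$ such functions and $q\ge1$,
$$\Big\|\max_{k\le N}|F_k(A)-\E F_k(A)|\Big\|_{L_q}\lesssim c\sqrt{q+\log N}.$$

\item[(F4)] \emph{Generic chaining} \cite[Chapter 2]{tal14}. Suppose that a mean zero process on a finite set $U$ satisfies
$$\P(|H_s-H_t|>u)\le2\exp\big(-\min\{u^2/d_2(s,t)^2,\ u/d_1(s,t)\}\big).$$
Then $\E\max_{s,t}|H_s-H_t|\lesssim\gamma_2(U,d_2)+\gamma_1(U,d_1)$, where $\gamma_1,\gamma_2$ are Talagrand's functionals. Taking products of partitions gives $\gamma_k(S\times T,d+d')\lesssim\gamma_k(S,d)+\gamma_k(T,d')$. For $T\subset\R^n$,
$$\gamma_2(T,\|\cdot\|_2)\lesssim w(T),\qquad\gamma_1(T,\|\cdot\|_\infty)\lesssim\E\sup_{x\in T}\sum_j\epsilon_jE_jx_j\lesssim\sqrt{\log(en)}\,w(T).$$
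The first inequality is the majorizing measure theorem and the second is from \cite{tal94}. The third follows by contraction, since $\epsilon_jE_j$ has the law of $\sqrt{2E_j}\,g_j$.

\item[(F5)] \emph{Decoupling} \cite[Section 6.1]{vershynin}. Let $v_j$ be independent mean zero random vectors, and let $(v_j')$ be an independent copy of $(v_j)$. For every bounded $U\subset\R^n$ and $q\ge1$,
$$\Big\|\sup_{x\in U}\Big|\sum_{j\ne k}x_jx_k\inp{v_j}{v_k}\Big|\Big\|_{L_q}\le4\,\Big\|\sup_{x\in U}\Big|\sum_{j,k}x_jx_k\inp{v_j}{v_k'}\Big|\Big\|_{L_q}.$$
\end{itemize}

\end{document}
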